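\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theo}{Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Geometric progressions in the shifted primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the numbers $p-1$, with $p$ prime, contain geometric
progressions of every length. More generally, for every $k$ there are
$x,d\geq 1$ and $b\geq 2$ such that $x(b+id)^j+1$ is prime for all
$0\leq i,j\leq k$.
\end{abstract}
\maketitle

The purpose of this note is to establish the following result.
\begin{Theo}
Let $a\neq 0$ and $k\geq 2$ be integers, and let the primes be coloured
with finitely many colours. Then there are arbitrarily large integers
$b$ such that, for some $d\geq 1$ and at least $b$ positive integers
$x$, the numbers
\[
x(b+id)^j+a\qquad(0\leq i,j\leq k)
\]
are all prime and have the same colour.
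\end{Theo}

The numbers with $j=1$ form an arithmetic progression, as in the theorem
of B.~Green and T.~Tao~\cite{GT1}. Those with $i=0$ give a geometric
progression of shifted primes $p-a$. For $a=\pm1$ this is a Cunningham
chain with the base $2$ replaced by $b$. Dickson's conjecture predicts
such progressions, but we know of no earlier proof that there are
infinitely many, even of length three. For fixed $b$ the forms $xb^j+a$
have infinite complexity in the sense of~\cite{GT2}, and in the
polynomial progressions of T.~Tao and T.~Ziegler~\cite{TZ} the
coefficient of $x$ does not vary. For $b$ coprime to $a$, the
Maynard--Tao method~\cite{M} yields $\gg\log n$ primes among the first
$n$ of these forms, but so few exponents need not contain a three-term
progression.

Theorem 1 also solves monomial equations in shifted primes. If $T$ is a
subtorus of $\mathbb{G}_m^n$ containing the scalars, then the points of
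$T$ of the form $(p_1-a,\ldots,p_n-a)$ are Zariski dense in $T$. Indeed,
let $y\mapsto(y^{e_1},\ldots,y^{e_n})$ be a one-parameter subgroup of $T$,
and use the scalars to make all $e_i\geq0$. By Theorem 1, a polynomial
vanishing at all these points vanishes at $(xy^{e_1},\ldots,xy^{e_n})$
identically in $x$ and $y$, and the union of the one-parameter subgroups
is dense in $T$. For example, the prime solutions of
$(p-1)(r-1)=(q-1)^2$ are Zariski dense on this quadric. The colouring in
Theorem 1 cannot be replaced by an arbitrary set of primes of positive
relative density, as the primes with $p-1$ squarefree show.

We sieve a large family of forms $zg+a$ and let a combinatorial argument
select the ones we need. D.~R.~Heath-Brown~\cite{HB} used this strategy
with a bounded family for the equation $d(n)=d(n+1)$. Our family grows
with $g$, and $z$ runs over smooth numbers, as in~\cite{AGP}. The
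configurations $x(b+id)^j$ were found in sets of positive multiplicative
density by V.~Bergelson~\cite{B}. Following him, we first find many
geometric progressions with the same initial term, and then an arithmetic
progression among their ratios. We have no lower bound for the
multiplicative density of the shifted primes, so both steps use the
transference principle of~\cite{GT1}, in the form due to D.~Conlon,
J.~Fox and Y.~Zhao~\cite{CFZ1}.

To state it, let $M>k$ be prime and $\Z_M=\Z/M\Z$. We write $\E$ for
averages, and for functions on $\Z_M$ we put
\[
\Lambda(f_0,\ldots,f_k)=\E_{n,h\in\Z_M}\prod_{j=0}^k f_j(n+jh).
\]
For $0\leq j\leq k$ and $\sigma\in\{0,1\}^{\{0,\ldots,k\}\setminus\{j\}}$
let $\psi_{j,\sigma}(y)=\sum_{i\neq j}(j-i)y_{i,\sigma_i}$. These are
$(k+1)2^k$ linear forms in the variables $y_{i,0},y_{i,1}\in\Z_M$. They
are pairwise linearly independent, since no two involve the same set of
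variables. Call a tuple $(\nu_0,\ldots,\nu_k)$ of nonnegative functions
\emph{$\eta$-pseudorandom} if for every set $\Omega$ of pairs
$(j,\sigma)$ the average
\[
S_\Omega=\E_y\prod_{(j,\sigma)\in\Omega}\nu_j(\psi_{j,\sigma}(y))
\]
satisfies $|S_\Omega-1|\leq\eta$.
\begin{Theo}
For given $k$, one can assign to every $f:\Z_M\to[0,\infty)$ a function
$\tilde f:\Z_M\to[0,1]$ so that the following holds. For every
$\varepsilon>0$ there is $\eta\in(0,1)$, depending only on $k$ and
$\varepsilon$, such that if $(\nu_0,\ldots,\nu_k)$ is $\eta$-pseudorandom
and $0\leq f_j\leq\nu_j$ for all $j$, then
\[
|\E f_j-\E\tilde f_j|\leq\varepsilon,\qquad
|\Lambda(f_0,\ldots,f_k)-\Lambda(\tilde f_0,\ldots,\tilde f_k)|
\leq\varepsilon.
\]
\end{Theo}
Here $\tilde f$ is a $[0,1]$-valued function nearest to $f$ in the cut
norm of order $k$. The statement combines the dense model theorem with
the relative simplex counting lemma, applied to the weighted hypergraph
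with edge weights $f_j(\sum_{i\neq j}(j-i)y_i)$; see
\cite[Sections 5--7]{CFZ2}.

We need two further combinatorial theorems. The density Hales--Jewett
theorem~\cite{FK} says that for $\delta>0$ and $t$ large, every subset of
$\{0,\ldots,k\}^t$ of density at least $\delta$ contains a combinatorial
line. This is a set of $k+1$ words which agree outside a nonempty set of
positions, the $j$-th word being equal to $j$ throughout that set.
Szemer\'edi's theorem~\cite{Sz}, with the averaging argument of
Varnavides~\cite{V}, says that $\Lambda(f,\ldots,f)$ has a positive lower
bound depending only on $k$ and $\gamma$ when $0\leq f\leq1$ and
$\E f\geq\gamma>0$.

\medskip
We turn to the proof of Theorem 1. Throughout, $X$ tends to infinity, and
implied constants may depend on $a$, $k$ and the number of colours. Put
\[
N=\lfloor(\log X)^{1/20}\rfloor,\qquad m=k(k+1)2^{k+1}+1.
\]
By Page's theorem \cite[Chapters 14 and 20]{D} there is a prime $\ell$,
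tending to infinity with $X$, such that every reduced class modulo $q$
contains $(1+o(1))y/(\varphi(q)\log y)$ primes of $(y,2y]$, uniformly for
$X\leq y\leq X^2$, $q\leq\exp((\log X)^{1/3})$ and $\ell\nmid q$. If there
is an exceptional character with conductor in this range, we take for
$\ell$ the largest prime factor of the conductor. This tends to infinity,
because the conductor does and is squarefree apart from a factor of at
most $8$. Otherwise any prime $\ell>X$ will do.

Let $L$ be the product of the primes $p\leq N^5$ other than $\ell$. Choose
$g$ uniformly at random among the integers in $(X,2X]$ which are
congruent to $1$ modulo each prime factor of $a$ and divisible by every
other prime factor of $L$. Let $\mathcal P$ be the set of primes
$p\leq N$ not dividing $a\ell$, and let $\mathcal D$ be the set of
positive integers up to $\exp(N^4)$ composed of primes in $\mathcal P$.
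For $z\in\mathcal D$ the number $gz+a$ runs through a reduced class
modulo $Lz$. Since $\log(Lz)\ll(\log X)^{1/4}$ and
$\varphi(Lz)=z\varphi(L)$, we have, uniformly in $z\in\mathcal D$,
\begin{equation}\label{pnt}
\mathbb P(gz+a\text{ is prime})=(1+o(1))\frac{L}{\varphi(L)\log X}.
\end{equation}

Suppose for the moment that we have a number $G$, and for every positive
rational $z$ a nonnegative function $W(z)$ of $g$, with the following
properties.
\begin{enumerate}
\item[(i)] $\varphi(L)\log X/(5mL)\leq G\ll\log X$.
\item[(ii)] If $z\in\mathcal D$ and $gz+a$ is prime, then $W(z)=G$.
\item[(iii)] Uniformly for $j\leq m$ and all $z_1,\ldots,z_j$, the mean
$\E_g W(z_1)\cdots W(z_j)$ is $O((\log X)^C)$, and it is $1+o(1)$ if the
$z_i$ are distinct. Here $C\geq m$ is an integer depending only on $m$.
\end{enumerate}
Put $s=20(C+1)$ and choose a prime $M$ with $(2N)^s<M<2(2N)^s$. Then
$M\asymp(\log X)^{C+1}$.

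These weights yield pseudorandom tuples in the following way. For
$0\leq j\leq k$ and $n\in\Z_M$ let $Z_j(n)$ be a set of at most $k$
positive rationals, independent of $g$, such that $Z_j(n)$ and $Z_j(n')$
are disjoint for $n\neq n'$. Put $\nu_j(n)=\prod_{z\in Z_j(n)}W(z)$. Let
$W_0$ be either $1$ or $W(z_0)$, where $z_0$ lies in none of these sets.
We claim that if $\eta>0$ is fixed and $\mathcal E$ is the event that
$(\nu_0,\ldots,\nu_k)$ is not $\eta$-pseudorandom, then
\begin{equation}\label{pseudo}
\E_g\big[W_0\,1_{\mathcal E}\,(1+\E\nu_0)\big]=o(1),
\end{equation}
uniformly in these choices.

To see this, write $S_\Omega^2$ as an average over two independent sets of
variables. Any two of the forms which occur take independent uniform
values. A given set $Z_j(n)$ meets $Z_{j'}(n')$ for at most $k$ values of
$n'$. Hence, for all but a proportion $O(1/M)$ of the values of the
variables, we are averaging a product of at most $m$ weights at distinct
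points, the factor $W_0$ included. By (iii),
\[
\E_gW_0S_\Omega^2=1+o(1)+O\big((\log X)^C/M\big)=1+o(1).
\]
The same holds for $\E_gW_0S_\Omega$ and $\E_gW_0$, so
$\E_gW_0(S_\Omega-1)^2=o(1)$. There are boundedly many sets $\Omega$, and
Chebyshev's inequality gives $\E_gW_01_{\mathcal E}=o(1)$. Since $\E\nu_0$
is one of the $S_\Omega$, we also have $\E_gW_0|\E\nu_0-1|=o(1)$ by
Cauchy's inequality. This proves (\ref{pseudo}).

\medskip
Next we choose the coefficients. Let $\mathcal S$ be the set of positive
integers below $M/2$ composed of primes in $\mathcal P$. As $M\asymp N^s$,
Dickman's asymptotic formula for smooth numbers and inclusion--exclusion
over the prime factors of $a$ give $|\mathcal S|\gg M$; the multiples of
$\ell$ account for only $o(M)$ integers. Let
\[
\mathcal F=\Big\{\prod_{p\in\mathcal P}p^{e_p}:\ 0\leq e_p<N\Big\}.
\]
An element of $\mathcal S$ has $O(\log N)$ prime factors, counted with
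multiplicity. So if $r$ is a product of boundedly many elements of
$\mathcal S$ and their inverses, then
\begin{equation}\label{folner}
|r\mathcal F\setminus\mathcal F|\ll\frac{\log N}{N}|\mathcal F|.
\end{equation}
Let $p_1,\ldots,p_s$ be the $s$ smallest primes in $\mathcal P$, and for
$u\in\Z^s$ put
\[
D(u)=p_1^{u_1}\cdots p_s^{u_s}\prod_{p\in\mathcal P}p^{2Nu_1}.
\]
This is an injective homomorphism into the positive rationals. The last
factor will make our ratios integers. Let $B=\{0,\ldots,N-1\}^s$. For
$v\in\mathcal F$ and $u\in B$ we have $\log(vD(u))\ll N^3$, so that
$vD(u)\in\mathcal D$. Embed $B$ in $\Z_M$ by
$\iota(u)=\sum_iu_i(2N)^{i-1}$. No carry occurs when two such numbers are
added, and their sum is less than $M$. Therefore every arithmetic
progression in $\iota(B)$ is the image of one in $B$.

Given a colour, put $F(z)=G$ if $z\in\mathcal D$ and $gz+a$ is a prime of
that colour, and $F(z)=0$ otherwise. For each positive rational $v$
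define two functions on $\Z_M$ by
\[
f_v(\iota(u))=1_{\mathcal F}(v)F(vD(u)),\qquad
\rho_v(\iota(u))=W(vD(u))\qquad(u\in B),
\]
with $f_v=0$ and $\rho_v=1$ outside $\iota(B)$. Then $0\leq f_v\leq\rho_v$
by (ii), and (\ref{pseudo}) applies, with $W_0=1$, to every tuple
$(\rho_{v_0},\ldots,\rho_{v_k})$. Since $|B|/M>2^{-s-1}$, it follows from
(\ref{pnt}) and (i) that for some colour
$\E_g\E_{v\in\mathcal F}\E f_v\geq5\delta$, where $\delta>0$ is
independent of $X$. We fix this colour. Theorem 2 and (\ref{pseudo}),
applied to $(\rho_v,\ldots,\rho_v)$, give
\begin{equation}\label{mean}
\E_g\E_{v\in\mathcal F}\E\tilde f_v\geq4\delta.
\end{equation}

\medskip
We now produce geometric progressions. Take $t$ from the density
Hales--Jewett theorem for this $\delta$. Independently of $g$ and of each
other, choose $v\in\mathcal F$ and $n,h_1,\ldots,h_t\in\Z_M$ uniformly,
and choose $r_1,\ldots,r_t$, each as the quotient of two independent
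uniform elements of $\mathcal S$. For a word $w\in\{0,\ldots,k\}^t$ put
\[
\xi_w=\tilde f_{vr_1^{w_1}\cdots r_t^{w_t}}(n+w_1h_1+\cdots+w_th_t)\in[0,1].
\]
By (\ref{folner}) and (\ref{mean}), each $\xi_w$ has expectation at least
$3\delta$, so $\xi_w\geq\delta$ with probability at least $2\delta$. Hence,
with probability at least $\delta$, the set of $w$ with $\xi_w\geq\delta$
has density at least $\delta$ and contains a combinatorial line. There are
at most $(k+2)^t$ lines. For one of them, the product of the $\xi_w$ along
the line therefore has expectation at least $4\kappa$, where
$4\kappa=\delta^{k+2}(k+2)^{-t}$.

Let $r$ be the product of the $r_i$ over the variable positions of this
line. The sum of the $h_i$ over these positions is uniform in $\Z_M$. The
other positions only translate $n$ and dilate $v$, and by (\ref{folner})
the dilation changes the expectation by $o(1)$. Thus
\[
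\E_{g,v,r}\,\Lambda(\tilde f_v,\tilde f_{vr},\ldots,\tilde f_{vr^k})
\geq4\kappa-o(1).
\]
Apply Theorem 2 with $\varepsilon=\kappa/2$. By (\ref{pseudo}), the cases
in which $(\rho_v,\ldots,\rho_{vr^k})$ is not pseudorandom contribute
$o(1)$ to the last average. So
$\E_{g,v,r}\Lambda(f_v,\ldots,f_{vr^k})\geq3\kappa$, that is,
\begin{equation}\label{count}
\frac1{M^2}\sum_{u,h}\E_{v,r}\E_g
\prod_{j=0}^k1_{\mathcal F}(vr^j)\,F\big(vD(u)(rD(h))^j\big)\geq3\kappa,
\end{equation}
where now $u,h\in\Z^s$ run over the pairs with $u,u+h,\ldots,u+kh\in B$.

Consider the terms in which the first coordinate of $h$ is zero. The
arguments of $F$ are distinct unless $rD(h)=1$, which for given $r$
happens for at most one $h$. By (ii) and (iii), these terms contribute
\[
\ll M^{-2}\big(N^{2s-1}+N^s(\log X)^C\big)=o(1).
\]
Since $r$ and $1/r$ have the same distribution, the substitution
\[
(v,r,u,h)\mapsto(vr^k,1/r,u+kh,-h)
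\]
shows that the terms with positive and with negative first coordinate of
$h$ contribute equally to (\ref{count}). The former thus contribute at
least $\kappa$. There are fewer than $M^2$ pairs $(u,h)$. We may
therefore fix one such pair, fix $v$, and fix all the elements of
$\mathcal S$ which make up $r$ except for one factor $n$ in the
numerator, in such a way that
\begin{equation}\label{geo}
\E_g\E_{n\in\mathcal S}\prod_{j=0}^kF\big(z(\beta n)^j\big)\geq\kappa,
\end{equation}
where $z=vD(u)$ and $\beta=D(h)r/n$ are now constants. Only primes in
$\mathcal P$ occur in $\beta$, and each has exponent at least
$2N-N-O(\log N)\geq N/2$. Hence $\beta$ is an integer, and
\[
M^k<2^{N/2}\leq\beta\leq\exp(O(N^3)).
\]
In particular $z$ and the numbers $z(\beta n)^j$, for $n\in\mathcal S$ and
$1\leq j\leq k$, are all distinct.

\medskip
To find an arithmetic progression among the ratios $\beta n$, regard
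$\mathcal S$ as a subset of $\Z_M$ and put
\[
f(n)=\prod_{j=1}^kF\big(z(\beta n)^j\big),\qquad
\nu(n)=\prod_{j=1}^kW\big(z(\beta n)^j\big)\qquad(n\in\mathcal S),
\]
with $f=0$ and $\nu=1$ elsewhere. Then $0\leq f\leq\nu$, and
(\ref{pseudo}) applies to $(\nu,\ldots,\nu)$ with $W_0=W(z)$. As
$|\mathcal S|\gg M$, (\ref{geo}) gives
\begin{equation}\label{last}
\E_g\big[F(z)\,\E f\big]\geq4\gamma
\end{equation}
for some $\gamma>0$ independent of $X$. Let $2\gamma'$ be the lower bound
in Szemer\'edi's theorem for the density $\gamma$, and take $\eta$ from
Theorem 2 with $\varepsilon=\min(\gamma,\gamma')$.

Call $g$ good if $F(z)\neq0$, $\E f\geq2\gamma$, and $(\nu,\ldots,\nu)$ is
$\eta$-pseudorandom. The $g$ violating the last condition contribute
$o(1)$ to (\ref{last}), by (\ref{pseudo}). Those with $\E f<2\gamma$
contribute at most $2\gamma\E_gW(z)=2\gamma+o(1)$. For good $g$ we have
$F(z)\E f\leq G\,\E\nu\leq2G$. So the probability that $g$ is good is
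$\gg1/\log X$.

Let $g$ be good. By Theorem 2 we have $\E\tilde f\geq\gamma$, and hence
$\Lambda(f,\ldots,f)\geq\gamma'$. The progressions with difference zero
contribute at most $G^{k(k+1)}/M=o(1)$. Thus the support of $f$ contains a
nonconstant progression of length $k+1$ in $\Z_M$. Since
$\mathcal S\subset[1,M/2)$, it is a progression of integers, which we
write as $n_0+in_1$ with $n_1\geq1$ and $0\leq i\leq k$. With
\[
x=gz,\qquad b=\beta n_0,\qquad d=\beta n_1,
\]
all the numbers $x(b+id)^j+a$ are primes of the chosen colour. There are
fewer than $M^2$ pairs $(n_0,n_1)$, so one of them serves for
$\gg X/(LM^2\log X)$ values of $g$. For large $X$ this exceeds $b$, since
$b\leq\exp(O(N^3))$. Finally $b\geq2^{N/2}$ tends to infinity, as
required.

\medskip
We still have to construct weights satisfying (i)--(iii). We use Selberg's
weights, expanded in Ramanujan sums $c_q$ as in the enveloping sieve of
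O.~Ramar\'e and I.~Z.~Ruzsa~\cite{RR}. For squarefree $q$ we have
$c_q=\prod_{p\mid q}c_p$, where $c_p(n)$ is $p-1$ if $p\mid n$ and $-1$
otherwise. Put $R=X^{1/(5m)}$ and
\[
G=\sum_{\substack{q\leq R\\(q,L)=1}}\frac{\mu^2(q)}{\varphi(q)},\qquad
W(z)=\frac1G\Bigg(\sum_{\substack{q\leq R\\(q,L)=1}}
\frac{\mu(q)}{\varphi(q)}c_q(gz+a)\Bigg)^2\quad(z\in\mathcal D),
\]
and let $W(z)=1$ for $z\notin\mathcal D$. The standard bounds
$(\varphi(L)/L)\log R\leq G\ll\log R$ give (i). If $gz+a$ is prime, it
exceeds $R$, so $c_q(gz+a)=\mu(q)$ for all $q\leq R$. This gives (ii).

For (iii) we may assume that all $z_i$ lie in $\mathcal D$. Multiplying
out the square and using $c_p^2=(p-1)+(p-2)c_p$, we obtain
\begin{equation}\label{ram}
W(z)=\sum_q\lambda_qc_q(gz+a),\qquad\lambda_1=1,\qquad
|\lambda_q|\leq\prod_{p\mid q}\frac3{p-1},
\end{equation}
where $q$ runs over squarefree products of primes $p\leq R$ not dividing
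$L$. To check the bound, note that a contribution to $\lambda_q$ comes
from a factorization $q=e_1e_2e_3$ and a pair of moduli $e_1e_3e_4$ and
$e_2e_3e_4$ in the square. It has absolute value at most
$1/(G\varphi(q)\varphi(e_4))$, and the sum of $1/\varphi(e_4)$ is at most
$G$. For $q=1$ the contributions are positive and both estimates are
equalities.

By the definition of $W$, the product $W(z_1)\cdots W(z_j)$ is a sum of at
most $R^{2m}$ functions of $g$. Each is bounded by $1$ and has a period
which is coprime to $L$ and at most $R^{2m}$. Up to an error
$O(R^{4m}L/X)=o(1)$, we may therefore treat the residues of $g$ modulo the
primes $p\nmid L$ as independent and uniform. For such a prime and
$I\subseteq\{1,\ldots,j\}$ put
\[
A_p(I)=\frac1p\sum_{g\bmod p}\ \prod_{i\in I}c_p(gz_i+a).
\]
As $p\nmid az_i$, each form $gz_i+a$ has one root modulo $p$, and two of
these roots coincide only if the corresponding $z_i$ are congruent. Thus
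$A_p(I)=0$ for $|I|=1$, and $A_p(I)\ll p^{|I|-1}$ for $|I|\geq2$. If the
$z_i$ are distinct modulo $p$, then $|A_p(I)|=|I|-1$ for all nonempty $I$.
Inserting (\ref{ram}) and separating the term in which every modulus
is $1$, we find that
\[
\big|\E_gW(z_1)\cdots W(z_j)-1\big|
\leq\prod_{\substack{p\leq R\\p\nmid L}}
\Bigg(1+\sum_{|I|\geq2}\Big(\frac3{p-1}\Big)^{|I|}|A_p(I)|\Bigg)-1+o(1).
\]
Each factor is $1+O_m(1/p)$, which gives the bound $O((\log X)^C)$ with
$C$ depending only on $m$.

If the $z_i$ are distinct, the factor at $p$ is $1+O_m(p^{-2})$ unless $p$
divides $\prod_{i<i'}(z_i-z_{i'})$. This nonzero integer has $O(N^4)$
prime factors, because $z_i\leq\exp(N^4)$. Every prime not dividing $L$
either equals $\ell$ or exceeds $N^5$. The product over $p$ is therefore
$1+O(1/\ell+1/N)=1+o(1)$. This establishes (iii) and completes the proof
of Theorem 1.

\end{document}
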